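\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Bohr}{Bohr}
\title{Quasipolynomial Bounds for Subsets\\ Avoiding Linear Combinations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every sufficiently large set $A$ of $n$ integers has a subset $B$ of size at least $\exp((\log n)^c)$ such that no sum of between $2$ and $(\log n)^c$ distinct elements of $B$ lies in $A$. Here $c>0$ is an absolute constant. The set $B$ can be chosen to avoid, simultaneously, all short integer linear combinations apart from those that are trivially unavoidable. The proof is an entropy argument that repeats an averaging step quasipolynomially many times inside Bohr sets of polylogarithmic rank.
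\end{abstract}

\section{Introduction}
Call $B\subseteq A$ \emph{$h$-avoiding} in $A$ if no sum of between $2$ and $h$ distinct elements of $B$ belongs to $A$.

\begin{question}\label{q}
How large an $h$-avoiding subset must every set of $n$ integers contain?
\end{question}

The case $h=2$ is a problem of Erd\H{o}s and Moser \cite{Er}; see also \cite[Problem 2]{Gr}. A greedy argument of Choi \cite{Cho} gives $\log_2 n$. The first superlogarithmic bound is due to Sudakov, Szemer\'edi and Vu \cite{SSV}. After improvements by Dousse \cite{Do} and Shao \cite{Sh}, Sanders \cite{Sa2} proved the following.

\begin{theorem}
Every set of $n$ integers has a $2$-avoiding subset of size $(\log n)^{1+\Omega(1)}$.
\end{theorem}

Beker \cite{Be} gave another proof through bounds for $k$-configurations, which are studied further in \cite{Zh}. That route cannot reach beyond $(\log n)^2$. In the other direction, Ruzsa \cite{Ru} constructed sets with no $2$-avoiding subset larger than $\exp(O(\sqrt{\log n}))$. For fixed $h\ge3$ the greedy argument gives about $\log n/\log\log n$, and we know of no superlogarithmic bound in the literature.

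We obtain a lower bound of the same shape as Ruzsa's upper bound, even when $h$ is a power of $\log n$. Throughout the paper $c=1/4000$. We have not tried to optimize this value, and the correct exponent remains open.

\begin{theorem}\label{sums}
If $n$ is sufficiently large and $h\le(\log n)^c$, then every set of $n$ integers has an $h$-avoiding subset of size at least $\exp((\log n)^c)$.
\end{theorem}

This is a special case of our main result, which allows coefficients of either sign.

\begin{theorem}\label{main}
Let $A$ be a set of $n$ integers, with $n$ sufficiently large. There is a set $B\subseteq A$ with $|B|\ge\exp((\log n)^c)$ such that $\sum_{b\in B}c_b\,b\notin A$ whenever the $c_b$ are integers, at least two of them are nonzero, and
\[\Big|\sum_{b\in B}c_b\Big|\ge2,\qquad \sum_{b\in B}|c_b|\le(\log n)^c.\]
\end{theorem}

Two nonzero coefficients are needed, as the form $2b$ on the powers of two shows. Coefficient sums $0$ and $\pm1$ must also be excluded: if $A=\{-N,\dots,N\}$ and $b_1<b_2<b_3$ are elements of $A$ of the same sign, then $b_2-b_1$ and $\pm(b_1-b_2+b_3)$ lie in $A$. Applying a generic homomorphism to $\Z$ extends both theorems to finite subsets of torsion-free abelian groups.

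\section{Notation and Strategy of Proof}
\subsection{Definitions and Notation}
Implied constants are absolute and logarithms are natural. Fix $h\ge2$, and let $G=\Z/p\Z$ for a prime $p>h$. Our conventions for Bohr sets are in Appendix \ref{app}.

\begin{definition}[Averages, chains]
Let $\cA$ be the set of fractions $a/b$ with $1\le|a|,|b|\le h$. Let $\cF$ be the set of tuples $f=(a_1,\dots,a_{|f|})$ of length $|f|\ge2$ of the form $a_u=c_u/s$, where the $c_u$ are nonzero integers, $\sum|c_u|\le h$, and $s=\sum c_u\ne0$. Thus $a_u\in\cA$, $\sum a_u=1$ and $|\cF|\le3^h$.

A \emph{$k$-chain} is a sequence $G\supseteq B_0\supseteq B_1\supseteq\cdots$ such that, among any $k$ distinct elements of $B_i$, there are distinct $x_1,\dots,x_{|f|}$ with $\sum a_ux_u\in B_{i+1}$ for some $f\in\cF$.
\end{definition}

Random variables take finitely many values, $H$ is Shannon entropy, and $I$ is mutual information. A \emph{law} is a probability distribution on $G$, and a nonempty set is identified with its uniform law. A law that appears as a summand stands for a fresh independent sample. If the law depends on a variable $W$, the sample is conditionally independent given $W$.

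\begin{definition}[Cost of a summand]
For a law $R$, possibly depending on $W$, put
\[\Delta(R,X\mid W)=H(X+R\mid W)-H(X\mid W).\]
We write $\Delta(R,X)$ when there is no conditioning.
\end{definition}

For a set $V$ we have $H(X\mid X+V)=\log|V|-\Delta(V,X)$. So $\Delta(V,X)$ measures how sparse $X$ is on translates of $V$. The following facts are standard, and also hold conditionally. The first is the inequality of Kaimanovich and Vershik \cite{KV}.

\begin{lemma}\label{calc}
Let $R,R',N$ be laws.
\begin{enumerate}
\item $0\le\Delta(R,X+N)\le\Delta(R,X)$.
\item $\Delta(R,X)\le\Delta(R+R',X)=\Delta(R',X)+\Delta(R,X+R')\le\Delta(R',X)+\Delta(R,R')$.
\item $\Delta(R,X)\le\Delta(R,X\mid W)\le\Delta(R,X)+I(X;W)$.
\item $\Delta(R,X)$ is concave in $R$.
\end{enumerate}
\end{lemma}

We use these without further comment. By (3), conditioning on an event of probability at least $1/2$ turns an upper bound $D$ for $\Delta(R,X\mid W)$ into $2D+2$. The same is true of upper bounds for $\log|S|-H(X)$, when $X$ takes values in $S$.

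\subsection{Strategy of Proof}
A counterexample to Theorem \ref{main} gives a $k$-chain that starts dense and soon becomes empty. To see why this cannot happen, it helps to picture subspaces in place of Bohr sets. One step along a chain may cost a factor of about $k^h$ in density. The loss can be recovered on a subspace, but then the codimension grows linearly with the number of steps. We therefore need a way to discard old constraints.

We show by induction on $m$ that $2^m-1$ steps can be taken at the price of a relative codimension $w$ that does not depend on $m$.
\begin{enumerate}
\item \emph{Two halves.} Apply the induction hypothesis twice, each time in many translates of a smaller subspace. The result has density about $e^{-2w}$.
\item \emph{Averaging.} Average until the entropy stops growing. A dependent random choice then produces an approximate subspace whose constraints are inherited from the two halves.
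\item \emph{Diffuseness.} Arrange that this approximate subspace shares few constraints with almost all members of any prescribed family of test subspaces.
\item \emph{Merging.} Repeat the construction many times, using earlier outputs as tests. Averaging different outputs leaves only their common constraints, and the codimension returns to $w$.
\end{enumerate}

The main new point is (3). An increment argument easily bounds the expected number of shared constraints, but (4) needs an exponentially small tail. We obtain one from an exponential moment bound that is proportional to the number of constraints \emph{surviving an arbitrary additional noise} (Definition \ref{diffuse}). Discarded constraints then cost nothing, and the bound passes through the induction.

The reduction to a dense problem uses the Balog--Szemer\'edi--Gowers and Freiman theorems, as in \cite{SSV,Sa2}. Lemma \ref{extract} is a local form of Tao's entropic Balog--Szemer\'edi--Gowers lemma \cite{Ta}, with no loss depending on the rank. Iterating until an energy stabilizes, so that a dependent random choice returns something structured, is also the principle of Raghavan's iterated sifting \cite{Ra}. To return to Bohr sets we use the method of Croot and Sisask \cite{CS} and Sanders \cite{Sa1}.

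\section{Reduction to a Cyclic Group}
We deduce Theorem \ref{main} from the following statement, proved in Section \ref{cyc}.

\begin{proposition}\label{chain}
Let $L$ be a sufficiently large integer. Suppose that $k\ge3$, $h\log k\le L$ and $L^{600}\le\log p\le2L^{600}$. If $(B_i)$ is a $k$-chain with $|B_0|\ge e^{-L}p$, then $B_{2^L-1}\ne\emptyset$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{chain}]
Put $h=\lfloor(\log n)^c\rfloor$, $k=\lceil\exp((\log n)^c)\rceil$ and $\Lambda=(\log n)^{2c}$. Suppose that every $k$-subset of $A$ has a combination of the stated kind in $A$. There are at most $(2k+1)^h=e^{O(\Lambda)}$ coefficient vectors.

\emph{The set $A$ occupies few scales.} Let $A_i=\{a\in A:2^i\le|a|<2^{i+1}\}$, let $t$ be the number of nonempty $A_i$, and put $q=\lceil\log_2h\rceil+4$. Call a nonempty level $A_i$ dominant if $|A_{i'}|\le2|A_i|$ whenever $|i-i'|\le q$. Moving repeatedly to a nearby level more than twice as large shows that every nonempty level is within $q\log_2n$ of a dominant one. Hence there are $b=\Omega(t/(q\log n)^2)$ dominant levels, more than $q$ apart, whose sizes lie in one interval $[z,2z)$.

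Choose $k$ independent uniform elements of their union. The probability that two share a level is at most $2k^2/b$. Otherwise each combination lies within $q$ levels of the largest element that it involves, and those levels contain at most $4z(2q+1)$ elements of $A$. Fix the coefficient vector and the index of that largest element, and condition on all the elements except one other with a nonzero coefficient. The combination then lies in those levels of $A$ with probability at most $4(2q+1)/b$. Some combination lies in $A$ whenever the elements are distinct, so a union bound gives $b\le e^{O(\Lambda)}$. Thus $t\le e^{O(\Lambda)}$.

Replacing $A$ by $-A$ if necessary, we find a power of two $x$ for which $S=A\cap[x,2x)$ has size at least $e^{-O(\Lambda)}n$. There is also an integer $T$ with $2\le T\le tq+2$ such that, for $y=2^{T-1}x$, no element of $A$ has absolute value in $[y,2^qy)$.

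\emph{A chain of rationals.} Let $M_i$ be the set of products of $i$ integers with absolute values in $[2,h]$. For $0\le i\le T$ we have $|M_i|\le2(T+1)^h$. Define
\[D_i=\Big\{z\in\Big[x-\frac{ix}{2T},\,2x+\frac{ix}{2T}\Big]: \ vz\in A\text{ and }|vz|<y\text{ for some }v\in M_i\Big\}.\]
Then $S\subseteq D_0$ and $D_T=\emptyset$. Put $k_1=8khT(T+1)^h$. Among any $k_1$ elements of $D_i$, some $k$ have the same multiplier $v$ and lie in an interval of length $x/(2hT)$. Our assumption gives distinct $z_u$ among them with $\sum c_uvz_u\in A$, where $s=\sum c_u$ satisfies $2\le|s|\le h$. The average $z=\sum(c_u/s)z_u$ is within $x/(2T)$ of $z_1$. Also $svz\in A$ and $|svz|<2hy$, which forces $|svz|<y$. Therefore $z\in D_{i+1}$.

\emph{A dense progression.} Sampling $k$ elements of $S$ shows that some fixed combination of independent elements of $S$ lies in $A$ with probability $e^{-O(\Lambda)}$. Fix all but two of its variables and apply the Cauchy--Schwarz inequality twice. This shows that $S$ has at least $e^{-O(\Lambda)}|S|^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem \cite{TV}, there is $S'\subseteq S$ with $|S'|\ge e^{-O(\Lambda)}n$ and $|S'+S'|\le K|S'|$, where $K=e^{O(\Lambda)}$.

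By \cite[Theorem 1.1]{Sa1}, $2S'-2S'$ contains a proper generalized arithmetic progression $P$ of dimension $O(\log^62K)$ and size at least $\exp(-O(\log^72K))|S'|$. The Pl\"unnecke--Ruzsa inequality gives $|S'-P|\le K^5|S'|$, so $S'$ has density at least $K^{-5}$ in a translate of $P$. The longest side of $P$ has length $\exp(\Omega(\Lambda^{-6}\log n))$.

Let $L=\lceil(\log n)^{5c}\rceil$ and choose $p$ as in Proposition \ref{chain}. Since $3012c<1$, the longest side is longer than $p$. Partitioning along it, we find a progression $\{a+dj:0\le j<N\}$ with $p/4\le N\le p$ in which $S$ has density $e^{-O(\Lambda)}$.

Let $B_i$ be the reduction modulo $p$ of the set of rationals $z$, with denominator prime to $p$, such that $a+dz\in\bigcup_{i\le i'\le T}D_{i'}$. These sets form a $Tk_1$-chain, and $h\log(Tk_1)=O(h^2\Lambda)\le L$. Moreover $|B_0|\ge e^{-L}p$, $B_T=\emptyset$ and $T<2^L$. This contradicts Proposition \ref{chain}.
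\end{proof}

\section{The Cyclic Case}\label{cyc}
Fix a chain as in Proposition \ref{chain}, and set
\[\ell=L^2,\quad J=L^{10},\quad\sigma=L^{16},\quad w=L^{20},\quad r=w^7,\quad\eta=\frac1{100J},\quad\delta=e^{-w^2}.\]
Every Bohr set below has rank at most $L^{325}$ and width at least $\exp(-L^{236})$, and so has at least $\sqrt p$ elements. In particular, a regular one satisfies $|V[1+10\sqrt\delta]|\le2|V|$. We write $o(1)$ for a quantity that is $O(\delta^{1/4})$.

\begin{definition}[Scales]
Let $V$ be a regular Bohr set. A variable or law is \emph{small for $V$} if it takes values in $V[\sqrt\delta]$. We write $V'\ll V$ if $V'$ is regular and $\lambda V'[2]\subseteq V[\delta]$ for every product $\lambda$ of at most $2J$ elements of $\cA$.

Fix $V^-\ll V$ with the same rank as $V$ and with $\wid V^-\ge e^{-2w^2}\wid V$. A regularization of $(h!)^{2J}V[\theta]$ with $\theta=\delta(h\cdot h!)^{-2J}/2$ will do. Let $V^{(i)}$ be the result of applying this operation $i$ times.
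\end{definition}

The relation $\ll$ is transitive. If $V'\ll V$, then a sum of at most $\delta^{-1/2}$ elements of the dilates $\lambda V'[2]$ is small for $V$.

\begin{lemma}\label{small}
Let $V$ be a regular Bohr set.
\begin{enumerate}
\item If $E$ is small for $V$, then $H(X+E+V\mid W)=H(X+V\mid W)+o(1)$, however $E$ depends on $X$ and $W$. Hence, for a small law $R$ and up to errors $o(1)$,
\[H(X+R)\le H(X+V),\quad\Delta(R,X)\le\Delta(V,X),\quad\Delta(R',X+V)\le\Delta(R',X+R).\]
\item Suppose that $\Omega$ includes $C=X+V$ and is conditionally independent of $W$ given $X$. If $R,N$ are laws depending on $W$ and are small for $V$, then
\[\Delta(R,X+N\mid W,\Omega)\le\Delta(R,X+N\mid W)+I(X;\Omega\mid C)+o(1).\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), regularity shows that the two conditional distributions are within $O(\sqrt\delta\rk V)$ in total variation. Their entropies therefore differ by $O(\sqrt\delta\rk V\log(p/\delta))$. The other claims follow from Lemma \ref{calc}.

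In (2), put $X^*=X+N+R$. Conditioning on $\Omega$ increases $\Delta$ by
\[I(X+N;\Omega\mid W)-I(X^*;\Omega\mid W)\le I(X;\Omega\mid W,X^*)\le I(X;C\mid W,X^*)+I(X;\Omega\mid C).\]
The first term on the right is at most $H(C-X^*\mid W)-\log|V|=o(1)$.
\end{proof}

To a regular Bohr set $U$ we attach the following scales:
\[V_j=U^{(3j+1)},\quad A_j=U^{(4J+7j)},\quad Y^+=U^{(11J+1)},\quad Y=Y(U)=U^{(11J+2)},\quad N_j=U^{(13J-j)}.\]
Here $0\le j\le J$ for $A_j$, and $0\le j\le J+1$ for $V_j$ and $N_j$. Note that $N_j$ increases with $j$. Given a law $t$, put
\[d_t(N)=\Delta(Y,t+N).\]
In the subspace picture, $d_t(N)$ counts the constraints of $t$ that survive the addition of $N$.

\begin{definition}[Tests, diffuse laws]\label{diffuse}
Let $0\le m\le L$. A \emph{test of height $m$} is a regular Bohr set $Q$ with $\rk Q\le r$ and $\wid Q\ge\exp(-2w^2(L+3-m))$. Put
\[g=2L\sigma,\qquad\psi_m(x)=\max\big(e^{(x-2m\sigma)/g}-1,\,0\big),\qquad\epsilon_m=10m(1+2/L)^{3m}\sigma^{-2}.\]
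Let $\nu$ be a distribution on tests of height $m$. A law $t$ is \emph{$(\nu,m,\epsilon)$-diffuse} if
\[\E_{Q\sim\nu}\,\psi_m\big(d_t(Q+N)\big)\le\epsilon\,d_t(N)\qquad\text{for every law }N.\]
\end{definition}

We have $\epsilon_m\le L^{-30}$, and every test satisfies $\log(p/|Q|)\le L^{182}$. If $Q$ has height $m\ge1$, then $Q^-$ has height $m-1$. Set $s_m=L^{12}+2(L-m)$. We can now state the inductive claim.

\begin{proposition}\label{ind}
Let $1\le m\le L$ and $i\ge0$. Let $U$ be regular with $\rk U\le1+(L-m)L^{323}$ and $\wid U\ge\exp(-(L-m)L^{234})$. Let $\nu$ be a distribution on tests of height $m$. Let $C$ be a random variable such that $B_i$ always has density at least $e^{-s_m}$ in $C+U$. Then there are variables $Z,W$, jointly distributed with $C$, and a law $t$ and a Bohr set $R$ depending on $W$, with the following properties.
\begin{enumerate}
\item $Z\in B_{i+2^m-1}$, and $Z-C$ is a sum of at most $h$ elements of $\bigcup_{a\in\cA}aU[2]$.
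\item $H(Z+Y)\ge H(C)-L^{15}$.
\item $\Delta(t,Z\mid W)\le L^{11}$.
\item Each $t$ is supported on $U$, is $(\nu,m,\epsilon_m)$-diffuse, and has $d_t(0)\le w$.
\item Always $R\ll Y$, $\rk R\le\rk U+r$, $\wid R\ge e^{-L^{51}}\wid U$, and $\Delta(R,t)\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{chain}, assuming Proposition \ref{ind}]
Take $m=L$, $i=0$, $U=G$ and $C=0$, and let $\nu$ be concentrated on $G$. Conclusion (1) gives an element of $B_{2^L-1}$.
\end{proof}

We begin by turning the chain property into a coupling. A random tuple $(f,\xi_1,\dots,\xi_{|f|})$ is \emph{symmetric} if, given $|f|$, its distribution is unchanged when the coefficients and the $\xi_u$ are permuted in the same way.

\begin{lemma}[Coupling]\label{couple}
Let $\mu$ be a probability distribution on a finite set $\Sigma$, let $x:\Sigma\to G$, and let $\Sigma'\subseteq x^{-1}(B_i)$. Suppose that a symmetric set of pairs from $\Sigma'$ is declared forbidden, that it contains all pairs with equal values of $x$, and that its $\mu^2$-measure is at most $(\eta/k)^2$. Then there is a random tuple $(f,\xi_1,\dots,\xi_{|f|})$ and an event, called success, such that:
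\begin{enumerate}
\item The tuple is symmetric given success and given failure, and $\xi_1$ has distribution $\mu$.
\item $I(\xi_1;1_{\rm success},f,\xi_2,\dots,\xi_{|f|})\le\ell$.
\item Success has probability at least $\mu(\Sigma')-\eta$. On success, no two of the $\xi_u$ form a forbidden pair and $\sum a_ux(\xi_u)\in B_{i+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a tuple from $\Sigma'$ valid if it has the two properties at the end of (3). Suppose $S\subseteq\Sigma'$ has $\mu(S)\ge\eta$. With probability at least $1/2$, a sample of $k$ independent points from $\mu$ conditioned on $S$ has no forbidden pair, and so contains a valid tuple. The valid tuples from $S$ therefore have total weight at least $\frac12(\eta/k)^h$, where a tuple has weight $\prod\mu(\xi_u)$.

Put $K=4(k/\eta)^h$. Consider the symmetric measures $\pi$ on valid tuples that are bounded by $K$ times the weight and whose first marginal $\pi_1$ is at most $\mu$. Take one of largest mass, and let $S=\{\xi\in\Sigma':\pi_1(\xi)<\mu(\xi)\}$. If $\mu(S)\ge\eta$, then some valid tuple from $S$ is strictly below its bound, since $\pi$ has mass at most $1$. We could then increase $\pi$ on its orbit. So $\mu(S)<\eta$, and $\pi$ has mass at least $\mu(\Sigma')-\eta$.

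Use $\pi$ on success. On failure take $f=(\frac12,\frac12)$, with $\xi_1,\xi_2$ independent and distributed proportionally to $\mu-\pi_1$. The joint distribution is at most $2K|\cF|$ times the product of $\mu$ with a probability distribution on the remaining data. The mutual information is thus at most $\log(2K|\cF|)\le\ell$.
\end{proof}

We will need the following observation about atoms.
\begin{quote}
$(*)$ If, given $C$, the variable $X$ lies in a set of size at most $2|V|$, and $H(X\mid C)\ge\log|V|-10w$, then $\PP\big(\PP(X\mid C)>e^{-\ell}\big)\le\eta$.
\end{quote}
Indeed, the positive part of $\log(2|V|\PP(X\mid C))$ has mean at most $10w+2$, and it exceeds $\frac12\log p-\ell$ on this event.

An \emph{averaging step at scale $V$}, for a given $B_i$, is the following operation on a variable $X$. Sample $C=X+V$. Apply Lemma \ref{couple} to the distribution of $X$ given $C$, taking $\Sigma'$ to be the points of $B_i$ of conditional probability at most $e^{-\ell}$ and forbidding only equal points. Write the tuple as $(f,X_1,\dots,X_{|f|})$ with $X_1=X$, and put
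\[Z=\sum_ua_uX_u,\qquad\Omega=(C,1_{\rm success},f,X_2,\dots,X_{|f|}).\]
We take $\Omega$ to be conditionally independent of all earlier variables given $X$. Given $\Omega$, the output $Z$ is a translate of $a_1X$. By $(*)$,
\begin{equation}\label{stay}
\PP(Z\in B_i)\ge\PP(X\in B_i)-2\eta\qquad\text{if }\Delta(V,X)\le4w.
\end{equation}

\begin{lemma}[Entropy of an average]\label{avg}
Let $N\ll N'\ll V$. Suppose that $(f,X_1,\dots,X_{|f|})$ is symmetric given $C$, and that $X_u\in C+V[1+\sqrt\delta]$. If $H(X_1+N\mid C,f,X_2,\dots,X_{|f|})\ge\log(2|V|)-D$, then
\[H\Big(\sum_ua_uX_u+N'\Big)\ge H(C)-h(D+2).\]
\end{lemma}
\begin{proof}
Let $n_u$ be independent samples from $N$, and let $T$ consist of $f$ and the differences $X_u+n_u-C$. Given $T$, the sum $\sum a_u(X_u+n_u)$ is a translate of $C$. By Lemma \ref{small}(1), the left side is therefore at least $H(C)-I(C;T)-o(1)$. Next,
\[I(C;T)\le\log|\cF|+\E|f|\cdot\log(2|V|)-H(T\mid C,f).\]
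Bound the last entropy below by the sum over $u$ of the entropy of $X_u+n_u$ given $C$, $f$ and the other $X_v$. Each term falls short of $\log(2|V|)$ by a nonnegative amount. By symmetry, the shortfall for each $u$ has mean at most $D$.
\end{proof}

The next lemma finds structure when an averaging step gains little entropy.

\begin{lemma}\label{extract}
Let $Z,\Omega$ come from an averaging step applied to $X$ at scale $V$. Suppose that
\[F\ll E_3\ll E_2\ll E_1\ll E_0\ll A\ll V\qquad\text{and}\qquad\Delta(F,Z)\ge\Delta(A,X)-D.\]
Let $S_u=(\Omega,X+E_0,\dots,X+E_u)$, and let $\tau_u$ be the law of $X$ given $S_u$. Then
\[\log|E_u|-\E H(\tau_u)\le\Delta(A,X)+\ell+o(1),\qquad\E\,\Delta(-\tau_{u+1},\tau_u)\le2D+3\ell+1\]
for $u=0,1,2$.
\end{lemma}
\begin{proof}
By Lemma \ref{small}, conditioning on $C$ and the coarser positions changes $\Delta(E_u,X)$ by $o(1)$, and $\Delta(E_u,X)\le\Delta(A,X)+o(1)$. Revealing the rest of $\Omega$ costs at most $\ell$. This gives the first inequality.

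For the second, write $X'=X_2$, let $S$ be $S_u$ with $X'$ omitted, and let $P=X+E_{u+1}$. Let $\tilde X$ be a conditionally independent copy of $X$ given $S_u$. Then $\tilde Z=Z+a_1(\tilde X-X)$ has the same distribution as $Z$. The quantity to be bounded is $H(\tilde X-X\mid S_u,P)-\E H(\tau_u)$, and
\begin{equation}\label{split}
H(\tilde X-X\mid S_u,P)\le H(\tilde Z\mid Z,S,P)+I(X,\tilde X;Z\mid S,P).
\end{equation}
Given $Z,S,P$, the variable $\tilde Z+F$ lies in a set of size at most $2|E_u|$. So the first term on the right is at most $\log(2|E_u|)-\Delta(F,Z)$.

The second term equals $H(Z\mid S,P)-H(X'\mid X,\tilde X,S)$. Both $a_1(X-P)$ and $F$ are small for $a_2A$, so
\[H(Z\mid S,P)\le H(Z+F\mid S,P)-\Delta(F,Z)\le H(X'+A\mid C)-\Delta(F,Z)+o(1).\]
By symmetry $I(X';X,S\mid C)\le\ell$. By conditional independence,
\[I(X';\tilde X\mid X,S)\le I(X';\tilde X\mid S)=I(X';X\mid S)\le\ell.\]
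Thus $H(X'\mid X,\tilde X,S)\ge H(X'\mid C)-2\ell$. Since $(X',C)$ and $(X,C)$ have the same distribution, the second term of \eqref{split} is at most $D+2\ell+o(1)$. Combining these estimates with the first inequality finishes the proof.
\end{proof}

For the rest of the section, fix $m$, $i$ and $U$ as in Proposition \ref{ind}. If $m\ge2$, assume that the proposition holds for $m-1$. In the next two lemmas, $\nu$ is any distribution on tests of height $m$, and $x$ is a point such that $B_i$ has density at least $e^{-s_m}$ in $x+U$. Write $B^*=B_{i+2^m-2}$.

\begin{lemma}[Two halves]\label{halves}
There are variables $X_0\in B^*\cap(x+U[1+4h\delta])$, $W_1$ and $W_2$, with $W_2$ determining $W_1$, and laws $Y_1,t_1,Y_2,t_2$ supported on $N_0$, as follows. The law $Y_1$ is fixed, $t_1$ and $Y_2$ depend on $W_1$, and $t_2$ depends on $W_2$. With $d_u(N)=\Delta(Y_u,t_u+N)$:
\begin{enumerate}
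\item $H(X_0+N_0)\ge\log|U|-O(L^{12})$.
\item Each of $\Delta(t_1,X_0+Y_2\mid W_1)$, $\Delta(t_2,X_0\mid W_2)$ and $\Delta(V,X_0+Y_1)$, for any $V\ll U$, is $O(L^{15})$.
\item Always $d_1(0),d_2(0)\le w$ and $\Delta(Y_2,t_1)\le2$, and for every law $N$,
\[\E_{Q\sim\nu}\,\psi_m\big(d_1(Q^-+N)+d_2(Q^-+N)+\sigma\big)\le(1+2/L)\,\epsilon_{m-1}\big(d_1(N)+d_2(N)\big)+6/\sigma.\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $m=1$, let $X_0$ be uniform on $B_i\cap(x+U)$ and let all four laws be concentrated at $0$. Assume from now on that $m\ge2$.

\emph{Stable Bohr sets.} Call a regular Bohr set $V$ stable for a distribution $\rho$ on tests if
\[\E_{Q\sim\rho}\,\Delta(R,Q)\ge\E_{Q\sim\rho}\,\Delta(V,Q)-1\]
for every $R\ll V$ with $\rk R\le\rk V+r$ and $\wid R\ge e^{-L^{51}}\wid V$. These expectations lie in $[0,L^{182}]$. Repeatedly replacing $V$ by a violating $R$ therefore leads to a stable set. The rank increases by at most $L^{322}$, and the width decreases by a factor of at most $\exp(L^{233})$.

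If $t,R$ come from Proposition \ref{ind} applied to a stable $V$, then
\[\Delta(Y(V),t+Q)\le\Delta(R,t)+\Delta(Y(V),Q+R)\le1+\Delta(V,Q)-\Delta(R,Q)+o(1).\]
Hence every such $t$ satisfies
\begin{equation}\label{mean}
\E_{Q\sim\rho}\,\Delta(Y(V),t+Q)\le3.
\end{equation}

\emph{The first half.} Let $\nu'$ be the distribution of $Q^-$ for $Q\sim\nu$. Starting from $N_0^-$, find $U'\ll N_0$ stable for $\nu'$. Let $C'$ be uniform on those $y\in x+U+U'$ for which $B_i$ has density at least $e^{-s_{m-1}}$ in $y+U'$. By averaging, there are at least $e^{-s_m-1}|U|$ such points. The induction hypothesis gives $Z',W_1,t_1,R$. Put $Y_1=Y(U')$.

\emph{The second half.} For each value of $W_1$, define a distribution $\nu''$ by
\[\nu''(Q)\propto e^{d_1(Q)/g}\,\nu'(Q).\]
Starting from $R^-$, find $U''\ll R$ stable for $\nu''$. Both $U'$ and $U''$ satisfy the rank and width conditions for $m-1$. Put $C''=Z'+U''$. Since $\Delta(U'',Z'\mid W_1)\le L^{11}+2$, Markov's inequality shows that, with probability at least $1/2$, the set $B_{i+2^{m-1}-1}$ has density at least $e^{-L^{12}}$ in $C''+U''$. Condition on this event. We still have
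\begin{gather*}
H(C')\ge\log|U|-O(L^{12}),\qquad H(Z'+Y_1)\ge\log|U|-O(L^{15}),\\
\Delta(t_1+R,C''\mid W_1)=O(L^{11}).
\end{gather*}
For each value of $W_1$, apply the induction hypothesis to $U''$, $\nu''$ and the conditional distribution of $C''$. Call the outputs $X_0,W_2,t_2$, include $W_1$ in $W_2$, and put $Y_2=Y(U'')$.

The difference $X_0-C'$ is small for $N_0$, which gives (1). The difference $X_0-Z'$ is small for $Y_1$, and $X_0+Y_1+V$ lies in a set of size at most $2|U|$. This gives the third bound in (2). The second is part of the induction hypothesis. For the first, $X_0-C''+Y_2$ is small for $R$, so
\[\Delta(t_1,X_0+Y_2\mid W_1)\le H(C''+t_1+R\mid W_1)-H(C''\mid W_1)+L^{15}+o(1)=O(L^{15}).\]
Similarly $\Delta(Y_2,t_1)\le\Delta(R,t_1)+o(1)\le2$.

\emph{The moment bound.} For $z\ge0$ we have $e^{z/g}\le1+3\psi_{m-1}(z)+2z/g$. The diffuseness of $t_1$ and \eqref{mean} therefore give
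\[\E_{Q\sim\nu'}\,e^{d_1(Q)/g}\le1+3\epsilon_{m-1}w+6/g\le1+2/L.\]
For $a,b\ge0$, treating $b\le\sigma$ and $b>\sigma$ separately shows that
\[\psi_m(a+b+\sigma)\le\psi_{m-1}(a)+e^{a/g}\big(\psi_{m-1}(b)+1_{b>\sigma}\big).\]
Take $a=d_1(Q+N)\le d_1(Q)$ and $b=d_2(Q+N)\le d_2(Q)$, and average over $Q\sim\nu'$. The first term contributes at most $\epsilon_{m-1}d_1(N)$. Passing to $\nu''$ and using the diffuseness of $t_2$ and \eqref{mean}, the second contributes at most $(1+2/L)(\epsilon_{m-1}d_2(N)+3/\sigma)$.
\end{proof}

\begin{lemma}[One run]\label{run}
There are an index $j<J$ and variables $X,W$, together with laws $t,t^+$ and a list $\Xi$ of at most $r$ frequencies, all three depending on $W$, such that:
\begin{enumerate}
\item $X\in B^*\cap(x+U[1+\sqrt\delta])$ and $H(X+N_J)\ge\log|U|-O(L^{13})$.
\item $\Delta(t+t^+,X\mid W)=O(L^{10})$.
\item Each $t$ is supported on $A_j^{(5)}$. For every $a\in\cA$, the dilate $at$ is $(\nu,m,\epsilon_m/(1+2/L))$-diffuse and $d_{at}(0)\le3w$.
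\item $\Delta(R,t^+)\le4$ for every law $R$ on $A_j^{(2)}[\delta]\cap\Bohr(\Xi,\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with Lemma \ref{halves}. For $0\le j\le J$, obtain $X_{j+1},\Omega_j$ from $X_j$ by an averaging step at scale $V_j$ for the set $B^*$. Every $X_j$ lies in $x+U[1+\sqrt\delta]$.

\emph{Entropy at large scales.} Put $e_j(u)=\Delta(U^{(u)},X_j+N_j)$ and $\bar e_j=e_j(3j+1)$, so that $\bar e_0=O(L^{12})$. For $a\in\cA$, the set $U^{(u+1)}$ is small for $aU^{(u)}$, and $aN_j$ is small for $N_{j+1}$. Conditioning on $\Omega_j$ and using Lemma \ref{small} gives
\[e_{j+1}(u+1)\le e_j(u)+\ell+o(1)\qquad(u>3j+1).\]
Consequently $\bar e_j=O(L^{12})$ for all $j$. For $j<J$ it also follows that
\[\omega_j:=H(X_j+V_j)-H(X_j+U^{(3j+5)})=\bar e_j-e_j(3j+5)+o(1)\le\bar e_j-\bar e_{j+2}+2\ell+o(1).\]
So the partial sums of the $\omega_j$ are $O(L^{12})$.

Let $N=U^{(3j+5)}$ and $C=X_j+V_j$. Then $H(X_j+N\mid C)\ge H(X_j+N)+\log|V_j|-H(C)=\log|V_j|-\omega_j$. Lemma \ref{avg} now gives
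\[H(X_{j+1}+V_{j+1})\ge H(X_j+V_j)-h(\omega_j+\ell+3).\]
Summing, and subtracting $\bar e_j$, we obtain
\begin{equation}\label{sat}
H(X_j+N_J)\ge\log|U|-O(L^{13})\qquad(j\le J).
\end{equation}

\emph{Stopping.} Put $D_j=\Delta(A_j,X_j)$. By Lemma \ref{halves},
\[D_0\le\Delta(A_0,X_0+Y_1)+w+\Delta(t_1,X_0+Y_2\mid W_1)+w+\Delta(t_2,X_0\mid W_2)\le3w.\]
Let $j<J$ be the first index with $D_{j+1}\ge D_j-3w/J$. For $u\le j$ we have $D_u\le3w$ and $\Delta(V_u,X_u)\le\bar e_u+D_u+o(1)\le4w$. So \eqref{stay} gives $\PP(X_j\in B^*)\ge0.98$.

Apply Lemma \ref{extract} to step $j$, with $A=A_j$, $F=A_{j+1}$, and $E_0,E_1,E_2,E_3$ equal to $A_j^{(1)},A_j^{(2)},A_j^{(5)},A_j^{(6)}$. Each $\Delta(-\tau_{u+1},\tau_u)$ has mean $O(L^{10})$, and $\log|E_1|-H(\tau_1)$ has mean at most $4w$.

\emph{Inheritance.} Let $\lambda$ be the product of the coefficients $a_1$ from steps $0,\dots,j-1$. Let $(R,N,\Theta)$ be any one of
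\[(Y^+,Y_1,\emptyset),\qquad(t_1,Y_2,W_1),\qquad(t_2,0,W_2).\]
Then $\Delta(R,X_0+N\mid\Theta)=O(L^{15})$. Let $\tau^*$ be the law of $X_j$ given $\Theta,\Omega_0,\dots,\Omega_{j-1},S_3$. Repeated use of Lemma \ref{small}(2) shows that $\E\,\Delta(\lambda R,\tau^*+\lambda N)=O(L^{15})$. Also
\[\Delta(-\lambda R,\tau_2-\lambda N)\le\Delta(-\tau^*,\tau_2)+\Delta(\lambda R,\tau^*+\lambda N).\]
Since $\E(\tau^*\mid S_3)=\tau_3$, concavity bounds the mean of $\Delta(-\tau^*,\tau_2)$ by that of $\Delta(-\tau_3,\tau_2)$. Hence the left side has mean $O(L^{15})$.

Let $W=(W_2,\Omega_0,\dots,\Omega_{j-1},S_3)$. Call $W$ good if
\begin{equation}\label{inh}
\Delta(-\lambda R,\tau_2-\lambda N)=O(L^{15})
\end{equation}
for all three choices, if $\Delta(-\tau_1,\tau_0)$ and $\Delta(-\tau_2,\tau_1)$ are $O(L^{10})$, and if $H(\tau_1)\ge\log|E_1|-400w$. With suitable constants, $W$ is good with probability at least $0.9$.

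For good $W$, let $t$ be a translate of $\tau_2$ supported on $E_2$. Let $\tau$ be $\tau_1$ conditioned on the set where $\tau_1(y)\le e^{900w}/|E_1|$. This set has measure at least $1/2$, so $\Delta(-\tau,\tau_0)\le2\Delta(-\tau_1,\tau_0)$. Put $t^+=-(\tau+\tau)$. Lemma \ref{ap} supplies $\Xi$ satisfying (4), and
\[\Delta(t+t^+,\tau_0)\le5\Delta(-\tau_1,\tau_0)+\Delta(-\tau_2,\tau_1)=O(L^{10}).\]
Let $X$ be a fresh sample from $\tau_0$, so that $X$ has the same distribution as $X_j$. Condition first on $W$ being good and then on $X\in B^*$. Together with \eqref{sat}, this gives (1) and (2).

\emph{Diffuseness.} Fix a good $W$ and $a\in\cA$, and put $\kappa=-a\lambda$. Apply Lemma \ref{calc}(2) successively with $\kappa Y^+,\kappa Y_1,\kappa t_1,\kappa Y_2,\kappa t_2$. By \eqref{inh}, every law $M$ satisfies
\[d_{at}(M)\le d_1\big((at+M)/\kappa\big)+d_2\big((at+M)/\kappa\big)+O(L^{15}).\]
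In particular $d_{at}(0)\le3w$. Given a law $N$, put $N'=(at+N)/\kappa$. Since $Q^-$ is small for $Q/\kappa$,
\[d_{at}(Q+N)\le d_1(Q^-+N')+d_2(Q^-+N')+\sigma.\]
In the other direction, $Y_1+t_1$ is small for $Y/\kappa$, so
\[d_1(N')+d_2(N')\le\Delta(Y_1,t_1+N')+\Delta(t_1,N')+2=\Delta(Y_1+t_1,N')+2\le d_{at}(N)+3.\]
If $d_{at}(N)<2\sigma$, then $\psi_m(d_{at}(Q+N))=0$ for every $Q$. Otherwise Lemma \ref{halves}(3) gives
\[\E_{Q\sim\nu}\,\psi_m\big(d_{at}(Q+N)\big)\le\big((1+2/L)^2\epsilon_{m-1}+3\sigma^{-2}\big)d_{at}(N)\le\frac{\epsilon_m}{1+2/L}\,d_{at}(N).\qedhere\]
\end{proof}

It remains to bring the bound $3w$ down to $w$, by merging many runs.

\begin{proof}[Proof of Proposition \ref{ind}]
We make the construction separately for each value $x$ of $C$. Put $b=\lceil3(k/\eta)^2\rceil$, and apply Lemma \ref{run} $Jb$ times in succession. To an output with frequency list $\Xi$, attach
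\[P=\Bohr(\Xi,1)^-\qquad\text{and}\qquad Q=P^-.\]
Then $Q$ is a test of height $m$. The first run uses the distribution $\nu$. Each later run uses $(1-1/L)\nu+\nu_{\rm old}/L$, where $\nu_{\rm old}$ is the average of the distributions of $Q$ over the earlier runs. In every run, each $at$ is then $(\nu,m,\epsilon_m)$-diffuse.

Fix an output $t$ of one run and $a\in\cA$, and sample $Q$ from a given earlier run. Markov's inequality gives
\begin{equation}\label{tail}
\PP\big(d_{at}(Q)>w-1\big)\le\frac{LJb\cdot3w\epsilon_m}{\psi_m(w-1)}\le e^{-\ell},
\end{equation}
because $Jb\le e^{2L}$ and $w/g=L^3/2$.

Keep $b$ runs that have the same index $j$. Let $\mu$ be the distribution of the label consisting of a uniformly chosen run among these and its outputs $W,X$. Under $\mu$ we have $H(X+N_J)\ge\log|U|-O(L^{13})$. Parts (2) and (3) of Lemma \ref{run} give $\Delta(N_J,X)\le4w$. Let $\Sigma'$ consist of the labels whose point has probability at most $e^{-\ell}$. By $(*)$, $\mu(\Sigma')\ge1-\eta$.

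Forbid a pair of labels if they have the same point, if they come from the same run, or if $d_{at}(Q)>w-1$ for some $a\in\cA$, where $t$ belongs to the later run and $Q$ to the earlier. By \eqref{tail}, the forbidden pairs have measure at most $(\eta/k)^2$. Apply Lemma \ref{couple} for the set $B^*$ and condition on success. Below, subscripts refer to the entries of the resulting tuple.

Put $Z=\sum a_uX_u$. This gives conclusion (1). The entropy of $X_1+N_J$ given $C$, $f$ and the other entries is at least $\log|U|-O(L^{13})$. Lemma \ref{avg} therefore gives conclusion (2).

Let $\{u,v\}=\{1,2\}$, where entry $u$ comes from the later run. Let $R^*$ be a regularization of $A_j^{(3)}\cap P_v$, and let $R$ be a regularization of $Y^-\cap Q_v$. The output law is
\[t=a_ut_u+R^*,\]
and the output $W$ consists of $C$, $f$, and the runs and side variables of the first two entries. Since $R$ is small for $R^*$, conclusion (5) holds.

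For either of the first two entries, revealing $f$ and all the other entries costs at most $\ell$ in Lemma \ref{run}(2), and conditioning on success at most doubles the result. Once they are revealed, $Z$ is a translate of the corresponding $a_1X_1$ or $a_2X_2$. Hence both $\Delta(a_ut_u,Z\mid W)$ and $\Delta(a_vt_v^+,Z\mid W)$ are $O(L^{10})$. Lemma \ref{run}(4) gives $\Delta(R^*,a_vt_v^+)\le4$, and conclusion (3) follows.

The law $t$ is supported on $U$. It is diffuse because $d_t(N)=d_{a_ut_u}(R^*+N)$. Finally, let $y$ be a sample from $Q_v$. Given $y+A_j^{(4)}$, it lies in a translate of $Q_v[2]\cap A_j^{(4)}[2]$, a set that is small for $R^*$. Both $Y$ and $a_ut_u$ are small for $A_j^{(4)}$. The two parts of Lemma \ref{small} therefore give
\[d_t(0)\le\Delta\big(Y,y+a_ut_u\mid y+A_j^{(4)}\big)+o(1)\le d_{a_ut_u}(Q_v)+o(1)\le w,\]
since the pair is not forbidden. This proves conclusion (4) and completes the induction.
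\end{proof}

\appendix
\section{Bohr Sets and Almost-Periodicity}\label{app}
Write $e_\gamma(x)=e^{2\pi i\gamma x/p}$, and let $\mu_S$ be the uniform law on $S$. For a nonempty list $\Gamma$ of frequencies in $G$, with positive widths $\rho_\gamma$, put
\[V=\Bohr(\Gamma,\rho)=\{x\in G:\|\gamma x/p\|\le\rho_\gamma\text{ for all }\gamma\in\Gamma\}.\]
The frequencies and widths are part of the data. We write $\rk V=|\Gamma|$ and $\wid V=\min(1,\min\rho_\gamma)$. The set $V[\theta]$ is obtained by multiplying every width by $\theta$. A nonzero dilate $\lambda V$ is a Bohr set of the same rank and width, and ranks add under intersection. We regard $G$ as $\Bohr(\{0\},1)$.

A Bohr set of rank $d$ is \emph{regular} if $\big||V[1+\theta]|/|V|-1\big|\le100d|\theta|$ whenever $|\theta|\le1/(100d)$. The next lemma is standard \cite[Section 4.4]{TV}; the proofs are unchanged when the widths vary with the frequency.

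\begin{lemma}
Every Bohr set satisfies $|V|\ge(\wid V)^{\rk V}p$. For some $\theta\in[1/2,1]$, the set $V[\theta]$ is regular.
\end{lemma}

We call such a $V[\theta]$ a \emph{regularization} of $V$. We need a local form of Chang's lemma \cite{Cha}, due to Sanders (see \cite[Section 6]{Sa1}), in which the new frequencies have their own widths.

\begin{lemma}\label{chang}
Let $V$ be regular of rank $d$, and let $T\subseteq V$ have density at least $e^{-D}$, where $D\ge1$. There is a list $\Xi$ of $O(D)$ frequencies such that, for every $\theta>0$,
\[|1-e_\gamma(y)|=O(d^2D\theta)\quad\text{whenever }|\E_Te_\gamma|\ge\tfrac12\text{ and }y\in V[\theta]\cap\Bohr(\Xi,\theta).\]
\end{lemma}
\begin{proof}
Put $b=\lceil16(D+2)\rceil$, and let $V'$ be a regularization of $V[1/(200bd)]$. Let $\pi$ be the law of the sum of $V[1+1/(100d)]$ and $2b$ copies of $V'$. Then $\mu_V\le2\pi$. Choose frequencies $\gamma_1,\gamma_2,\dots$ with $|\E_Te_{\gamma_u}|\ge1/2$ for as long as every nontrivial $\{0,\pm1\}$-combination $\gamma'$ of them has $|\E_{V'}e_{\gamma'}|<1/2$.

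Suppose that $b$ frequencies are chosen. Let $\Phi=\prod_u(1+\frac14\mathrm{Re}\,\zeta_ue_{\gamma_u})$, where $|\zeta_u|=1$ and $\zeta_u\E_Te_{\gamma_u}\ge1/2$. Then $\E_\pi\Phi\le1+3^b4^{-b}\le2$, so $\E_T\Phi\le4e^D$. But $\E_T\log\Phi\ge b/16$, which contradicts Jensen's inequality.

So the process stops earlier. Let $\Xi$ be the chosen list, with $0$ added. Every $\gamma$ in the statement differs from a $\{0,\pm1\}$-combination of $\Xi$ by some $\gamma'$ with $|\E_{V'}e_{\gamma'}|\ge1/2$. By regularity, $|1-e_{\gamma'}(y)|\le2\|\mu_{V'+y}-\mu_{V'}\|_1=O(d^2D\theta)$.
\end{proof}

The last lemma is an entropy version of the almost-periodicity results of \cite{CS,Sa1}. The parameters are those of Section \ref{cyc}. It is essential that the number of new frequencies does not depend on the rank.

\begin{lemma}\label{ap}
Let $V$ be regular of rank $d\le L^{325}$, and put $K=1000w$. Let $\tau$ be a law on a translate of $V$ with $\tau(x)\le e^K/|V|$ for all $x$. There is a list $\Xi$ of at most $r$ frequencies such that $\Delta(R,\tau+\tau)\le4$ for every law $R$ on $V[\delta]\cap\Bohr(\Xi,\delta)$.
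\end{lemma}
\begin{proof}
We may assume that $\tau$ is supported on $V$. Let $t=\tau*\tau$, $u=\mu_V*\mu_V$ and $u^+=\mu_V*\mu_{V[1+\delta]}$. Then $t\le e^{2K}u$, and $u^+(x+y)\ge u(x)/2$ for $y\in V[\delta]$. Define $\phi=\log(1+t/u^+)$ on the support of $u^+$, and $\phi=0$ elsewhere, so that $0\le\phi\le3K$. Put $F(y)=\E\,\phi(t+y)$. We will find $\Xi$ such that
\begin{equation}\label{flat}
|F(y)-F(0)|\le1\qquad\text{for }y\in V[\delta]\cap\Bohr(\Xi,\delta).
\end{equation}
This suffices. Indeed, Gibbs' inequality for the law $u^+e^\phi/2$ gives
\[H(t+R)\le2\log2+1-\E_{x\sim t}\big(\phi(x)+\log u(x)\big)\le H(t)+3+\E_{x\sim t}\log\frac{u^+(x)}{u(x)}.\]
By Jensen's inequality, the last term is at most $\log(1+e^{2K}\|u^+-u\|_1)\le1$.

To prove \eqref{flat}, put $M=2K$, $\beta=1/(10M)$, $V^*=V[1+1/(100d)]$ and $\chi(x)=\E\,\phi(x+\tau)$. Sample $a=(a_1,\dots,a_b)$ independently from $\tau$, for a suitable $b=O(K^5)$. By Hoeffding's inequality, for each $x$ the average $b^{-1}\sum_v\phi(x+a_v)$ differs from $\chi(x)$ by more than $\beta/2$ with probability at most $e^{-2K}$. Call $a\in V^b$ good if this happens for at most a $2e^{-2K}$ proportion of $x\in V^*$. There are at least $\frac12e^{-Kb}|V|^b$ good tuples, and each satisfies
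\[\Big|b^{-1}\sum_v\E\,\phi(\tau+y+a_v)-F(y)\Big|\le\beta\qquad\text{for all }y\in V[1/(100d)].\]

Let $V'$ be a regularization of $V[1/(500Md)]$. Since $|V+V'|\le2|V|$, there is a tuple $a$ for which
\[T=\{z\in V':a+(z,\dots,z)\text{ is good}\}\]
has density at least $e^{-2Kb}$ in $V'$. If $z,z'\in T$, then $|F(y+z-z')-F(y)|\le2\beta$ whenever both arguments lie in $V[1/(100d)]$. Let $S$ be a sum of $M$ independent copies of $T-T$, each the difference of two independent samples from $T$. Then $|\E F(y+S)-F(y)|\le1/5$ for $y\in V[\delta]$.

On $V[1/(100d)]$, the function $F$ agrees with $\sum_x\tau(x)(\chi1_{V^*})(x+y)=\sum_\gamma c_\gamma e_\gamma(y)$. By the Cauchy--Schwarz inequality and Parseval's identity, $\sum|c_\gamma|\le\|\tau\|_2\|\chi1_{V^*}\|_2\le e^K$. Averaging over $S$ multiplies $c_\gamma$ by $|\E_Te_\gamma|^{2M}$. The frequencies with $|\E_Te_\gamma|<1/2$ then contribute at most $4^{-M}e^K$.

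For the others, apply Lemma \ref{chang} to $T\subseteq V'$. It gives a list $\Xi$ of $O(K^6)\le r$ frequencies for which $|1-e_\gamma(y)|=O(d^3K^7\delta)\le e^{-2K}$ on $V[\delta]\cap\Bohr(\Xi,\delta)$. These estimates together prove \eqref{flat}.
\end{proof}

\end{document}
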